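\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\K}{\mathsf K}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rt}{\widetilde R}
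\newcommand{\Op}{O_\prec}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Critical perpetuities and band matrices]{Critical matrix perpetuities and the localization length of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the matrix perpetuity
\[
P_j=M_{j+1}^*P_{j+1}M_{j+1}+B_j
\]
generated by the continued fraction of a one-dimensional random band matrix of width $n$, real ($\beta=1$) or complex ($\beta=2$). This perpetuity becomes critical as $n\to\infty$. Its convergence is governed by the smallest nonnegative Lyapunov exponents $\gamma_1\le\gamma_2\le\cdots$ of the band matrix.

We prove that, for every energy $E\in(-2,2)$ and every fixed $k$,
\[
\gamma_k=\frac{k-1+1/\beta}{(4-E^2)\,\sigma}\bigl(1+O(n^{-1/4+\eps})\bigr),
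\]
where $\sigma$ is the conductance of the variance profile. The entries need not be Gaussian. For the standard band matrix the localization length is therefore asymptotic to $\beta(4-E^2)n^2/6$. This confirms the predicted value of the localization length, its doubling from the real to the complex case, and the equal spacing of the exponents. We also show that the rescaled perpetuity converges to Dufresne's law with tail index one.
\end{abstract}

\maketitle

\section{Introduction}
We consider two coupled recursions for $n\times n$ random matrices,
\begin{align}
X_j&=V_j-E-A_jX_{j-1}^{-1}A_j^*,\label{eq:cf}\\
P_j&=M_{j+1}^*P_{j+1}M_{j+1}+B_j,\qquad M_j=-A_jX_{j-1}^{-1}.\label{eq:perp}
\end{align}
Here $V_j$ and $A_j$ are the diagonal and subdiagonal blocks of a random band matrix $H$, the energy $E$ is real, and $B_j$ is a positive definite function of $X_j$. Equation \eqref{eq:cf} is a matrix continued fraction, and \eqref{eq:perp} is the perpetuity equation attached to its linearization. The perpetuity is given by the usual series when the products $M_j\cdots M_2$ decay exponentially.

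One motivation comes from the large-dimensional theory of affine recursions. Free perpetuities $\mathbb X\stackrel d=\mathbb A\mathbb X\mathbb A^*+\mathbb B$ were introduced in \cite{BKS}. Le Bihan and Ko\l odziejek \cite{LK} proved that their polynomial models converge to them, and Ko\l odziejek and Szpojankowski \cite{KS} did the same for orthogonally invariant matrix models. Both general convergence theorems are subcritical, in the sense that $\tau(\mathbb A^*\mathbb A)<1$. At the critical value $\tau(\mathbb A^*\mathbb A)=1$ heavy tails appear in the limit, and the convergence of the matrix series depends on corrections of order $1/n$ which the limit does not see. These corrections can be computed in isotropic models \cite{GBL,GT,RiV}, some of which serve as idealizations of disordered wires. Equation \eqref{eq:perp} comes from the Hamiltonian of such a wire. Its coefficients are neither independent nor isotropic, and we shall see that it is critical at every energy in the bulk.

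The other motivation is Anderson localization. The matrix $X_j^{-1}M_j\cdots M_2$ is the corner block of the Green function of $H$ on $j$ consecutive blocks. Its singular values decay at the rates $\gamma_1\le\gamma_2\le\cdots$ given by the Lyapunov exponents of $H$, and $n/\gamma_1$ is the localization length. Casati, Molinari and Izrailev \cite{CMI} found numerically that this length is of order $n^2$. Fyodorov and Mirlin \cite{FM} obtained it from a supersymmetric $\sigma$-model, as a multiple of $(4-E^2)n^2$. The theory of thick wires also predicts that it doubles when real entries are replaced by complex ones, and that the smallest exponents are equally spaced; see \cite{Dor,EL} and the survey \cite{Bee}.

On the mathematical side, Schenker \cite{Sch} proved localization on the scale $n^8$. For Gaussian models this was lowered to $n^7$ in \cite{PSSS} and to $n^4$ in \cite{CS,CPSS}. Drogin \cite{Dro} reached the scale $n^2$, while Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER} proved delocalization on scales up to $n^{2-\eps}$. Together these results determine the power of $n$. To our knowledge, exact asymptotics for Hamiltonians of this kind were known only perturbatively, when the disorder tends to zero at fixed $n$; see \cite{SS} and the related \cite{BD}.

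We prove two results. The first, Theorem~\ref{thm:main}, states that for $|E|<2$ and fixed $k$,
\begin{equation}\label{eq:main}
\gamma_k=\frac{k-1+1/\beta}{(4-E^2)\,\sigma}\bigl(1+O(n^{-1/4+\eps})\bigr),\qquad n\to\infty.
\end{equation}
Here $\beta=1$ for real and $\beta=2$ for complex entries, and $\sigma$ is the conductance of one period of the electrical network with conductances $\E|H_{xy}|^2$. If all entries with $|x-y|\le n$ have the same variance, then
\[
\frac n{\gamma_1}\sim\frac\beta6\,(4-E^2)\,n^2 .
\]
The second, Theorem~\ref{thm:perp}, states that the terms of the perpetuity series converge after rescaling to an exponential Brownian martingale, and that their sum converges to Dufresne's law. We assume that the entries are sub-Gaussian with bounded densities. The spectral edges, and exponents whose index grows with $n$, are not treated.

The proof interpolates between the matrix and its free limit. We reveal $H$ row by row and replace the rows not yet revealed by their semicircular self-energy. A corner of the resulting resolvent is almost a martingale, and its quadratic variation is an electrical resistance. This construction is related to the martingale of Sabot and Zeng \cite{SZ} for wired boundary conditions, and to the method of characteristics in \cite{vSW}. The resistance is computed from a random version of the Wiener--Hopf factorization for ladder heights \cite{Spi}. No local law for band matrices is used.

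\subsection*{Structure of the paper}
Section~\ref{sec:preli} defines the model and gathers the standard tools. Section~\ref{sec:ex} recalls an isotropic perpetuity for which the answer is explicit. In Section~\ref{sec:wired} we introduce the wired resolvent and show that it forgets the boundary condition. Products of two and three resolvents are studied in Section~\ref{sec:prod}. The two theorems are stated and proved in Section~\ref{sec:main}. Appendix~\ref{app} contains the proof of a renewal lemma.

\section{Preliminaries}\label{sec:preli}

\subsection{Band matrices - notation and properties}
Let $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$. Fix a constant $C_0$. Intervals of sites are intervals in $\Z$.

\begin{definition}\label{def:band}
A band matrix of width $n$ is a random Hermitian matrix $H=(H_{xy})_{x,y\in\Z}$ over $\F$, with independent centered entries for $x\le y$, whose law is invariant under the shift by $n$, and which has the following properties. We write $S_{xy}=\E|H_{xy}|^2$.
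\begin{itemize}
\item[(i)] $\sum_yS_{xy}=1$ for every $x$.
\item[(ii)] The support of $S$ is either $\{|x-y|\le n\}$ or $\{|\lceil x/n\rceil-\lceil y/n\rceil|\le1\}$, and $C_0^{-1}\le nS_{xy}\le C_0$ on it.
\item[(iii)] If $\beta=2$ and $x\neq y$, then $\re H_{xy}$ and $\im H_{xy}$ are independent and have equal variances.
\item[(iv)] Each of the variables $\zeta=\sqrt n\re H_{xy}$, $\sqrt n\im H_{xy}$ which is not identically zero has a density bounded by $C_0$ and satisfies $\E\exp(\zeta^2/C_0)\le2$.
\end{itemize}
The conductance of $H$ is
\[
\sigma=\min\Bigl\{\sum_{x=1}^n\sum_{y>x}S_{xy}(\varphi(y)-\varphi(x))^2\colon\ \varphi\colon\Z\to\R,\ \varphi(\cdot+n)=\varphi+1\Bigr\}.
\]
\end{definition}

\begin{lemma}\label{lem:phi}
Let $\varphi$ be a minimizer. Then $S\varphi=\varphi$, $cn\le\sigma\le Cn$, and $|\varphi(x)-\varphi(y)|\le C$ for $|x-y|\le4n$. Moreover, for every $N$,
\begin{equation}\label{eq:current}
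\sum_{x\le N<y}S_{xy}(\varphi(y)-\varphi(x))=\sigma .
\end{equation}
\end{lemma}
\begin{proof}
The identity $S\varphi=\varphi$ is the Euler--Lagrange equation. It shows that the left-hand side of \eqref{eq:current} does not depend on $N$. Multiplying it by $\varphi(N+1)-\varphi(N)$ and summing over a period identifies it with $\sigma$. The test function $x/n$ gives $\sigma\le Cn$. By (ii), the variance of $\varphi$ on an interval of length $n$ is at most $C\sigma/n$. Using overlapping intervals, the same holds for length $10n$. This yields $\sigma\ge cn$ and, together with $S\varphi=\varphi$, the pointwise bound.
\end{proof}

\begin{example}
If $S_{xy}$ depends only on $x-y$, then $\varphi(x)=x/n$ and $\sigma=\frac1{2n}\sum_yy^2S_{0y}$. For the standard band matrix, $S_{xy}=(2n+1)^{-1}\one_{|x-y|\le n}$, this gives $\sigma=(n+1)/6$. In the Wegner orbital model, where $S_{xy}=a/n$ between neighboring blocks, $\varphi(x)=\lceil x/n\rceil$ and $\sigma=an$.
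\end{example}

\begin{notation}
We fix $E\in(-2,2)$ and $k\ge1$, and put
\[
m=\frac{-E+i\sqrt{4-E^2}}2,\qquad \xi=(4-E^2)\sigma=4(\im m)^2\sigma .
\]
Thus $|m|=1$ and $1/m=-E-m$. The constants $c,C>0$ depend only on $C_0,E,k$, and $n$ is large. For a square matrix, $\im R=(R-R^*)/(2i)$.

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(n^{-p})$ for every $p$. We write $X\prec a$, or $X=\Op(a)$, if $\|X\|\le n^\eps a$ w.o.p.\ for every $\eps>0$.
\end{notation}

\subsection{Transfer matrices and the continued fraction}
The $j$th block consists of the sites $((j-1)n,jn]$. Let $V_j$ be the $(j,j)$ block of $H$ and $A_j$ the $(j,j-1)$ block. In the variables $(-A_{j+1}^*u_{j+1},u_j)$, the equation $Hu=Eu$ has the iid transfer matrices
\[
T_j=\begin{pmatrix}-(V_j-E)(A_j^*)^{-1}&A_j\\-(A_j^*)^{-1}&0\end{pmatrix}.
\]
They preserve the standard symplectic form, so $\|T_j^{-1}\|=\|T_j\|$. The determinant of $A_j$ is a product of $n$ pivots, each with density at most $Cn$. Since $\|A_j^{-1}\|\le\|A_j\|^{n-1}/|\det A_j|$, we get
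\begin{equation}\label{eq:logT}
\E(\log\|T_j\|)^4\le n^C .
\end{equation}
The Lyapunov exponents of $(T_j)$ thus exist and have the form $\pm\gamma_1,\dots,\pm\gamma_n$, where $0\le\gamma_1\le\dots\le\gamma_n$; see \cite{BL}.

We start \eqref{eq:cf} from $X_1=V_1-E$. All $X_j$ are a.s.\ invertible, because the diagonal entries of $H$ have densities. In \eqref{eq:perp} we take
\[
B_j=\im\,(X_j-mD)^{-1},\qquad D=\diag\Bigl(\sum_{y>n}S_{xy}\Bigr)_{1\le x\le n}.
\]
For $\Psi\in\F^{n\times k}$ of rank $k$, let
\[
\Psi_j=M_j\cdots M_2\Psi,\qquad \Phi_j=\Phi_j(\Psi)=\log\det(\Psi_j^*B_j\Psi_j).
\]
Finally, $G_j=X_j^{-1}M_j\cdots M_2$ is the $(j,1)$ block of $(H|_{[1,jn]}-E)^{-1}$. We denote its $k$th largest singular value by $s_k(G_j)$.

\begin{lemma}\label{lem:lyap}
We have $|\Phi_j-\Phi_{j-1}|\le C(\log\|T_j\|+\log n)$. Suppose that $\limsup_j\Phi_j(\psi)/j<0$ a.s.\ for every coordinate vector $\psi$. Then, a.s.,
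\[
\lim_{j\to\infty}\frac1j\max_\Psi\Phi_j(\Psi)=-2(\gamma_1+\dots+\gamma_k),\qquad \lim_{j\to\infty}\frac1j\log s_k(G_j)=-\gamma_k,
\]
where the maximum is over the matrices formed by $k$ distinct coordinate vectors.
\end{lemma}
\begin{proof}
Since $c/n\le D\le1$, we have $n^{-C}(1+X_j^2)^{-1}\le B_j\le n^C(1+X_j^2)^{-1}$. The matrix $T_j$ maps $\mathcal L_{j-1}$ onto $\mathcal L_j:=\{(X_ju,u)\colon u\in\F^n\}$ and acts on $u$ by $(M_j^*)^{-1}$. In orthonormal bases, the restriction of $T_j\cdots T_2$ to $\mathcal L_1$ is therefore $(\Gamma_j^*)^{-1}$, where
\[
\Gamma_j=(1+X_j^2)^{-1/2}M_j\cdots M_2(1+X_1^2)^{1/2}.
\]
In particular, $\Gamma_j\Gamma_{j-1}^{-1}$ and its inverse have norm at most $\|T_j\|$, which gives the first claim.

Under the hypothesis, $\|\Gamma_j\|$ decays exponentially, so every nonzero vector of $\mathcal L_1$ grows exponentially. The Oseledets subspace of nonpositive exponents has dimension at least $n$, and hence is a complement of $\mathcal L_1$. The singular values of $(\Gamma_j^*)^{-1}$ thus grow at the rates $\gamma_1,\dots,\gamma_n$. This proves the first limit. Wegner's estimate $\P(\|X_j^{-1}\|>t)\le n^C/t$ and the Borel--Cantelli lemma give $\log(1+\|X_j^{-1}\|)=o(j)$, and the second limit follows.
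\end{proof}

\subsection{Probabilistic estimates}
We use the following standard facts \cite{Ver,HH}. The restriction of $H$ to an interval of length at most $2n$ has norm at most $C$ w.o.p. If $h$ is a part of a column of $H$, and $v$ and $\Omega$ are a deterministic vector and matrix, then
\begin{equation}\label{eq:HW}
\|v^*h\|_{L^p}\le C_pn^{-1/2}\|v\|,\qquad \|h^*\Omega h-\E h^*\Omega h\|_{L^p}\le C_pn^{-1/2}\|\Omega\| .
\end{equation}
A martingale difference has \emph{size} $a$ if its conditional $L^p$ norm is at most $C_pa$ for every $p$. By Burkholder's inequality, a sum of martingale differences of sizes $a_i$ is $\Op((\sum a_i^2)^{1/2})$.

\begin{theorem}[\cite{RV}, Theorem 1.1]\label{thm:RV}
If a random vector has independent real coordinates with densities bounded by $K$, then its orthogonal projection onto a subspace of dimension $d$ has a density bounded by $(CK)^d$.
\end{theorem}

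\subsection{Renewal equations}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:renewal}
Let $\Lambda$ be an interval. Let $\K(y,x)$, $x\in\Lambda$, $y\in\Z$, be bounded by $C/n$ and vanish unless $0<y-x\le2n$. Write $(I-\K)^{-1}=I+U$ on $\Lambda$, and let $x<y$ be in $\Lambda$.
\begin{itemize}
\item[(a)] If $\sum_{z'>z}\bigl(S_{zz'}+|\K(z',z)-m^2S_{zz'}|\bigr)\le1+n^{-1/5}$ for all $z\in\Lambda$, then
\[
|U(y,x)|\le Cn^{-1}e^{-c(y-x)/n}.
\]
\item[(b)] If $\K(z',z)\ge S_{zz'}/2$ for $z'>z$ and $\sum_{z'}\K(z',z)=1$ for all $z\in\Lambda$, then there are numbers $u(y)=O(1/n)$ such that
\[
|U(y,x)-u(y)|\le Cn^{-1}e^{-c(y-x)/n}.
\]
\end{itemize}
\end{lemma}

\section{Motivating example}\label{sec:ex}
Suppose for a moment that $B_j=I$ and that the $M_j$ are independent, with iid centered Gaussian entries in $\F$ of variance $1/n$. The limit of $M_j$ is a circular element $\mathbb A$ with $\tau(\mathbb A^*\mathbb A)=1$, so the perpetuity is critical. For a deterministic $n\times k$ matrix $\Psi$ with orthonormal columns, $\det(\Psi^*M_j^*M_j\Psi)$ is a product of independent variables $\chi^2_{\beta(n-i+1)}/(\beta n)$, $i\le k$. As in \cite{New}, the $k$th singular value of $M_j\cdots M_2$ therefore decays at the rate
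\[
-\frac12\,\E\log\frac{\chi^2_{\beta(n-k+1)}}{\beta n}=\frac{k-1+1/\beta}{2n}+O(n^{-2}).
\]
For $k=1$ the terms of the perpetuity series form a multiplicative martingale. On the time scale $2n$ it converges to $\exp(2\beta^{-1/2}\mathsf B_t-2t/\beta)$, where $\mathsf B$ is a standard Brownian motion.

We will show that the perpetuity of a band matrix behaves in the same way, with $2n$ replaced by $\xi$. The weight $B_j=\im(X_j-mD)^{-1}$ is chosen so that the martingale property survives approximately.

\section{The wired resolvent}\label{sec:wired}
We allow an arbitrary boundary condition. Let $\Sigma\in\F^{n\times n}$ be Hermitian, and let $H^\Sigma$ be $H|_{[1,\infty)}$ with $\Sigma$ added to its first block. We regard the columns of $\Psi$ as vectors supported on $[1,n]$. \emph{All estimates below are uniform in $\Sigma$ and $\Psi$.}

Let $\FF_N$ be the $\sigma$-field generated by $H|_{[1,N]}$, and let $\E_N$ be the conditional expectation given $\FF_N$. When an identity at step $N$ is stated on an event in $\FF_{N-1}$, the martingale differences in it are multiplied by the indicator of that event.

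\begin{definition}
Let $S_y=\diag(S_{xy})_x$ and $D_N=\sum_{y>N}S_y$. The wired resolvent is
\[
R_N=\bigl((H^\Sigma-E-mD_N)|_{[1,N]}\bigr)^{-1},
\]
extended by zero. For $y>N$ we put
\[
Y_N=\im\Psi^*R_N\Psi,\qquad \theta_N(y)=\sum_{x=1}^NS_{xy}\bigl(R_N(x,x)-m\bigr),\qquad \Theta_N=\max_{y>N}|\theta_N(y)|.
\]
\end{definition}

The inverse exists a.s., since all principal submatrices of $H^\Sigma-E$ are a.s.\ invertible. It satisfies the Ward identity
\begin{equation}\label{eq:ward}
\im R_N=(\im m)R_N^*D_NR_N=(\im m)R_ND_NR_N^*,
\end{equation}
and hence $\|D_N^{1/2}R_ND_N^{1/2}\|\le1/\im m$. For $\Sigma=0$, block elimination gives
\[
\Psi^*R_{jn}\Psi=\sum_{i<j}\Psi_i^*X_i^{-1}\Psi_i+\Psi_j^*(X_j-mD)^{-1}\Psi_j,\qquad\text{so that}\qquad \Phi_j=\log\det Y_{jn}.
\]

Let $J_N=\{x\in[1,N]\colon S_{x,N+1}>0\}$. By Definition~\ref{def:band}, $J_N\subset(N-2n,N]$ and $J_N\subset J_{N-1}\cup\{N\}$. Moreover, $S$ is positive on $J_N\times J_N$, the matrix $D_N$ vanishes on $[1,N]\setminus J_N$, and $D_N\ge c$ on $[N-n/2,N]$.

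\subsection{A norm bound}
Let $\NN_N$ be the event that, for $R\in\{R_N,R_N^*\}$ and all $t\in\C^k$,
\[
\|\one_{J_N}R\one_{J_N}\|\le C_2,\qquad \|\one_{J_N}R\Psi t\|^2\le C_2\,t^*Y_Nt .
\]
By \eqref{eq:ward}, it holds a.s.\ for $N\le n/2$ if $C_2$ is large. For larger $N$ we write $J=J_N$ and $W=H|_J$, and eliminate the sites of $[1,N]\setminus J$. For $u$ supported on $J$, the vector $v=\one_JR_N(u+\Psi t)$ then solves
\begin{equation}\label{eq:schur}
(W+\Sigma_N-mD_N)v=u+\Psi't .
\end{equation}
Here $\Sigma_N$ is Hermitian, and $\Sigma_N,\Psi'$ are matrices over $\F$ which are independent of $W$. Let $\nu_N$ be the largest dimension of a subspace of $\C^J$ on which $\|v\|+\|\Sigma_Nv\|\le C_1\|D_N^{1/2}v\|$.

\begin{lemma}\label{lem:norm}
There are constants $c_1,C_1,C_2$ such that, for each $N>n/2$, the following hold w.o.p.
\begin{itemize}
\item[(i)] If $\Theta_N\le n^{-1/4}$, then $\nu_N\ge2c_1n$.
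\item[(ii)] If $\nu_N\ge c_1n$, then $\NN_N$ occurs.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $\im\Tr D_NR_N\ge cn-2n\Theta_N$. The bounded matrix $D_N^{1/2}R_ND_N^{1/2}$ therefore has at least $4c_1n$ singular values larger than $c$. By \eqref{eq:ward},
\[
\|\one_JR_ND_N^{1/2}\|_{\rm HS}^2\le Cn\im\Tr S_{N+1}R_N\le Cn,
\]
so at most $2c_1n$ singular values of $\one_JR_ND_N^{1/2}$ exceed a suitable constant. Thus, for $u$ in a subspace of dimension at least $2c_1n$, the vector $v=\one_JR_ND_N^{1/2}u$ satisfies $\|v\|\le C\|u\|\le C\|D_N^{1/2}v\|$. By \eqref{eq:schur} and $\|W\|\le C$, also $\|\Sigma_Nv\|\le C\|u\|$.

(ii) Condition on $\Sigma_N$ and $\Psi'$, and let $\Pi$ project onto the orthogonal complement of the columns of $\Psi'$. We claim that, for a small constant $\delta$, w.o.p.
\begin{equation}\label{eq:lower}
\|\Pi(W+\Sigma_N)v\|+\|D_N^{1/2}v\|\ge\delta\|v\|,\qquad v\in\F^J .
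\end{equation}
Put $\|v\|_*^2=\|v\|^2+\|\Pi\Sigma_Nv\|^2$. When $\|W\|\le C$, a unit vector violating \eqref{eq:lower} lies in
\[
\mathcal A=\{v\in\F^J\colon\|v\|=1,\ \|v\|_*\le C,\ \|D_N^{1/2}v\|\le\delta\}.
\]
With respect to $\|\cdot\|_*$, the form $\|D_N^{1/2}v\|^2$ has at least $c_1n$ eigenvalues not smaller than $C_1^{-2}$. Hence $\mathcal A$ has a $\delta$-net for $\|\cdot\|_*$ with at most $C^n\delta^{-\beta(|J|-c_1n)}$ points.

Fix a point $v$ of the net, and project $Wv$ onto $\operatorname{ran}\Pi\cap v^\perp$, a space of real dimension $d\ge\beta(|J|-k-1)$. The adjoint of this linear function of $W$ is $w\mapsto(wv^*+vw^*)/2$, which is $2^{-1/2}$ times an isometry for the Hilbert--Schmidt norm. By Theorem~\ref{thm:RV}, the projection has density at most $(C\sqrt n)^d$. Therefore
\[
\P\bigl(\|\Pi(W+\Sigma_N)v\|\le C\delta\bigr)\le C^n\delta^{\beta(|J|-k-1)}.
\]
The union bound over the net is $C^n\delta^{\beta(c_1n-k-1)}\le e^{-n}$ for small $\delta$. This proves \eqref{eq:lower}. For $\beta=1$ it extends to complex $v$, with $\delta/2$ in place of $\delta$.

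For the solution of \eqref{eq:schur} we now get $\|v\|\le C\|u\|+C\|D_N^{1/2}v\|$. By \eqref{eq:ward}, $(\im m)\|D_N^{1/2}v\|^2$ is at most $\|u\|\|v\|$ if $t=0$, and equals $t^*Y_Nt$ if $u=0$. This gives both bounds for $R_N$. For $R_N^*$, replace $m$ by $\bar m$.
\end{proof}

\subsection{Adding one row}
Let $N>n$ and $h=(H_{xN})_{1\le x<N}$. This vector is supported on $J_{N-1}$ and has covariance $S_N$. Put
\[
\Rt=\bigl((H^\Sigma-E-mD_N)|_{[1,N-1]}\bigr)^{-1},\qquad \pp=e_N-\Rt h,\qquad \qq=e_N-\Rt^*h .
\]
We have $R_{N-1}=\Rt+m\Rt S_NR_{N-1}$. So on $\NN_{N-1}$ the matrix $\Rt$ obeys the same bounds as $R_{N-1}$, and replacing one by the other changes the bounded quantities below by $O(1/n)$. The Schur complement formula reads
\[
R_N=\Rt+g\,\pp\qq^*,\qquad 1/g=H_{NN}-E-mD_N(N,N)-h^*\Rt h .
\]
Since $\im\Rt\ge0$ and $D_N(N,N)\ge c$, we always have $|g|\le C$. It follows that
\begin{equation}\label{eq:incr}
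\delta_N:=R_N-R_{N-1}=g\,\pp\qq^*-m\Rt S_N\Rt-m^2\Rt S_N\Rt S_NR_{N-1}.
\end{equation}
Write $\vartheta_N=\theta_{N-1}(N)$ and $\chi=h^*\Rt h-\Tr S_N\Rt-H_{NN}$. From $1/m=-E-m$ and $\sum_xS_{xN}=1$ we obtain, on $\NN_{N-1}$,
\begin{equation}\label{eq:g}
g=m+gm\bigl(\chi+\vartheta_N+O(1/n)\bigr).
\end{equation}
The term $O(1/n)$ is $\FF_{N-1}$-measurable, and $\chi$ is a martingale difference of size $n^{-1/2}$.

For $y>N$ we define three kernels,
\begin{align*}
\kappa(y,N)&=\E_{N-1}\pp^*S_y\pp=S_{Ny}+\Tr S_y\Rt S_N\Rt^*,\\
\tilde\kappa(y,N)&=\E_{N-1}\qq^*S_y\qq=S_{Ny}+\Tr S_y\Rt^*S_N\Rt,\\
\K(y,N)&=m^2\E_{N-1}\qq^*S_y\pp=m^2\bigl(S_{Ny}+\Tr S_y\Rt S_N\Rt\bigr).
\end{align*}
We set them equal to zero for $y\le N$. They vanish for $y\ge N+2n$, and they are $O(1/n)$ on $\NN_{N-1}$. By the Ward identity for $\Rt$, the traces in the first two lines sum over $y>N$ to $\im\Tr S_N\Rt/\im m$. With the Cauchy--Schwarz inequality this gives, on $\NN_{N-1}$,
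\begin{equation}\label{eq:colsum}
\sum_{y>N}\bigl(S_{Ny}+|\K(y,N)-m^2S_{Ny}|\bigr)\le\sum_y\kappa(y,N)=\sum_y\tilde\kappa(y,N)=1+O(|\vartheta_N|+1/n).
\end{equation}

\subsection{Loss of memory}

\begin{proposition}\label{prop:stab}
For $n^3\le N\le4n^3$, the event $\NN_N$ holds w.o.p.\ and $\Theta_N\prec n^{-1}$.
\end{proposition}
\begin{proof}
Fix $\eps\in(0,1/12)$. All sites in this proof are at most $4n^3$.

\emph{Step 1: local stability.} Suppose that $\NN_{N-1}$ occurs and $|\vartheta_N|\le n^{-1/4}$. Then \eqref{eq:g} gives $g=m+m^2(\chi+\vartheta_N)+\Op(n^{-1}+|\vartheta_N|^2)$. By \eqref{eq:HW}, $\chi'=\qq^*S_y\pp-\E_{N-1}\qq^*S_y\pp$ has size $n^{-3/2}$. From \eqref{eq:incr},
\begin{align*}
\theta_N(y)-\theta_{N-1}(y)&=g\,\qq^*S_y\pp-m\E_{N-1}\qq^*S_y\pp+O(n^{-2})\\
&=\K(y,N)\vartheta_N+\bigl(\K(y,N)\chi+m\chi'\bigr)+\Op(n^{-2}+n^{-1}|\vartheta_N|^2).
\end{align*}
The middle term is a martingale difference of size $n^{-3/2}$, and $\theta_x(y)=0$ for $x\le y-2n$. Hence, if $N>3n$ and $\Theta_x\le\tau\le n^{-1/4}$ for $N-2n\le x<N$, Lemma~\ref{lem:norm} and summation give
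\begin{equation}\label{eq:theta}
\theta_N(y)=\sum_{x\le N}\K(y,x)\vartheta_x+\Op(n^{-1}+\tau^2).
\end{equation}
For $y=N+1$ this is a renewal equation for $\vartheta$. By \eqref{eq:colsum}, Lemma~\ref{lem:renewal}(a) applies to it. We insert the resulting bound on $\vartheta$ back into \eqref{eq:theta}. Thus w.o.p., for all $N'\ge n$ and $\tau\le n^{-1/4}$,
\begin{equation}\label{eq:improve}
\Theta_N\le\tau\ \text{ for }N\ge N'\quad\Longrightarrow\quad\Theta_N\le n^\eps(n^{-1}+\tau^2)\ \text{ for }N\ge N'+n\log^2n .
\end{equation}

\emph{Step 2: one good boundary condition.} We use Cauchy averaging, as in Lloyd's model \cite{Llo}. Let $Z_1,\dots,Z_n$ be iid Cauchy variables with location $\re m$ and scale $\im m$, independent of $H$. Take
\[
\Sigma^{(0)}=\diag(-d_xZ_x)_{x\le n},\qquad d_x=\sum_{z\le0}S_{zx},
\]
and reveal $Z_N$ together with the $N$th row. Formula \eqref{eq:incr} now holds for $N\le n$ as well, with the additional term $-d_NZ_N$ in $1/g$. As a function of $Z_N$, the pivot $g$ is bounded and analytic in the upper half-plane. Its average $\hat g$ over $Z_N$ is thus its value at $Z_N=m$, and $\hat g$ satisfies \eqref{eq:g}. The sums in \eqref{eq:colsum} decrease by $d_N$.

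The computation of Step 1 therefore applies from $N=1$ on, with the additional martingale differences $(g-\hat g)\qq^*S_y\pp$ of size $1/n$. As long as $\Theta_x\le n^{-1/4}$ for all $x<N$, we get \eqref{eq:theta} with error $\Op(n^{-1/2})$. Since $\Theta_0=0$, Lemma~\ref{lem:renewal}(a) and induction on $N$ show that w.o.p.\ $\Theta_N\le n^{-1/3}$ for all $N$.

\emph{Step 3: all boundary conditions.} Choose Hermitian matrices $\Sigma^{(1)},\dots,\Sigma^{(n)}=\Sigma$ over $\F$, independent of $H$, such that each $\Sigma^{(i+1)}-\Sigma^{(i)}$ has rank at most one. Lemma~\ref{lem:norm} and \eqref{eq:improve} hold w.o.p.\ for all of them simultaneously.

Suppose that $\Theta^{(i)}_N\le n^{-1/3}$ for $N\ge N'$, where $N'\ge n$. Passing from $i$ to $i+1$ changes both $R_N$ and the Schur complement $\Sigma_N$ by matrices of rank at most one. Thus $\nu_N^{(i+1)}\ge2c_1n-1$, and $\NN_N$ occurs for both boundary conditions. Consequently,
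\[
\Theta_N^{(i+1)}\le\Theta_N^{(i)}+C/n\le n^{-1/4},\qquad N\ge N'.
\]
By \eqref{eq:improve}, $\Theta^{(i+1)}_N\le n^{-1/3}$ for $N\ge N'+n\log^2n$. After $n$ such steps we reach $\Sigma$. Two further applications of \eqref{eq:improve} give $\Theta_N\le2n^{-1+\eps}$ for $N\ge n^3$.
\end{proof}

\section{Products of resolvents}\label{sec:prod}
Throughout this section,
\[
\ell=\lfloor n^{1/4}\rfloor,\qquad N_1=3n^3,\qquad N_0=N_1-\ell n,\qquad N_2=N_1+\ell n,
\]
and $N_0\le N\le N_2+4n$. The matrix $Y_{N_0}$ is positive definite, and it is real if $\beta=1$. We replace $\Psi$ by $\Psi Y_{N_0}^{-1/2}$, so that $Y_{N_0}=I$. By Proposition~\ref{prop:stab} and \eqref{eq:g}, $g=m+\Op(n^{-1/2})$.

We write $\simeq$ for equality up to a martingale difference of size $1/n$ and an error $\Op(n^{-3/2})$. A sum of $2n$ such discrepancies is $\Op(n^{-1/2})$. An $\FF_{N-1}$-measurable vector $v$ supported on $[1,N-1]$ is called \emph{bounded} at step $N$ if
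\[
\|\one_{J_{N-1}}R_{N-1}v\|+\|\one_{J_{N-1}}R_{N-1}^*v\|\le C.
\]
On $\NN_{N-1}$, vectors of norm $O(1)$ supported on $J_{N-1}$ are bounded. So are the columns of $\Psi$ if $Y_{N-1}\le2$. For bounded $v,v'$, \eqref{eq:HW} and \eqref{eq:incr} give
\begin{equation}\label{eq:one}
v^*\pp,\ \qq^*v'\prec n^{-1/2},\qquad v^*\delta_Nv'\simeq0 .
\end{equation}

\begin{lemma}\label{lem:iso}
We have $Y_N=I+\Op(n^{-1/4})$. If $N\ge N_0+2n$, $x\in J_N$, and $v$ is a deterministic unit vector supported on $J_N$, then
\[
R_N(x,x)-m,\quad v^*R_N\Psi,\quad\Psi^*R_Nv\ \prec\ n^{-1/2}.
\]
\end{lemma}
\begin{proof}
Summing \eqref{eq:one} for as long as $Y_{N-1}\le2$ gives $Y_N=I+\Op(\ell n^{-1/2})$, and the first claim follows by induction. The second follows from $R_x(x,x)=g$ and \eqref{eq:one}. Next, $v^*R_{N-2n}\Psi=0$. At a later step $x\le N$, the part of $v$ on $[1,x-1]$ is covered by \eqref{eq:one}. The coordinate $v_x$ contributes $\bar v_xg\,\qq^*\Psi$, which is a martingale difference of size $|v_x|n^{-1/2}$ up to $\Op(|v_x|/n)$. Summation gives the third claim, and the last one is proved in the same way.
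\end{proof}

Let $\Delta$ be a deterministic diagonal matrix of norm $O(1)$ which vanishes on $[1,N-1]\setminus J_{N-1}$. Write $R=R_{N-1}$. For bounded $v,v'$ we have
\begin{equation}\label{eq:two}
\begin{aligned}
v^*(R_N^*\Delta R_N-R^*\Delta R)v'&\simeq\E_{N-1}[\pp^*\Delta\pp]\;v^*R^*S_NRv',\\
v^*(R_N\Delta R_N^*-R\Delta R^*)v'&\simeq\E_{N-1}[\qq^*\Delta\qq]\;v^*RS_NR^*v',\\
v^*(R_N\Delta R_N-R\Delta R)v'&\simeq m^2\E_{N-1}[\qq^*\Delta\pp]\;v^*RS_NRv'.
\end{aligned}
\end{equation}
Indeed, the terms linear in $\delta_N$ are covered by \eqref{eq:one}, since vectors such as $\Delta Rv'$ are bounded. In the first line the quadratic term is $|g|^2(\pp^*\Delta\pp)(v^*\qq\qq^*v')+\Op(n^{-3/2})$. By \eqref{eq:HW}, $|g|^2\pp^*\Delta\pp$ is within $\Op(n^{-1/2})$ of $\E_{N-1}\pp^*\Delta\pp$. The last factor differs from $v^*\Rt^*S_N\Rt v'$ by a martingale difference of size $1/n$. The other two lines are obtained in the same way.

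\subsection{Products without complex conjugation}

\begin{proposition}\label{prop:flat}
Let $N_1<N\le N_2$, and let $\Delta$ be a deterministic diagonal matrix of norm $O(1)$ supported on $J_{N-1}$. Then, with $R=R_{N-1}$,
\[
\Psi^*R\Delta R\Psi\prec n^{-1/2},\qquad\Psi^*RS_NRS_NR\Psi\prec n^{-5/2}.
\]
\end{proposition}
\begin{proof}
Put $f(y)=n\Psi^*R_{y-1}S_yR_{y-1}\Psi$. Summing the last line of \eqref{eq:two} with $\Delta=nS_y$ gives $f=\K f+\Op(n^{-1/2})$ for $y>N_0+2n$. Since $f=O(1)$, Lemma~\ref{lem:renewal}(a) yields $f(y)\prec n^{-1/2}$ for $y\ge N_0+\ell n/3$. Summing the same line for a general $\Delta$ now proves the first estimate.

For $y,y'>N$ let $\Delta=nS_y$, $\Delta'=nS_{y'}$ and $F_N(y,y')=\Psi^*R_N\Delta R_N\Delta'R_N\Psi$. Substitute $R_N=R+\delta_N$. The terms with one factor $\delta_N$ are $\simeq0$. Those with two adjacent factors are evaluated as in \eqref{eq:two}. The remaining terms add up to
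\[
\Psi^*\delta_N\Delta R_N\Delta'\delta_N\Psi=g^2\,(\qq^*\Delta R_N\Delta'\pp)\,\Psi^*\pp\qq^*\Psi+\Op(n^{-3/2}).
\]
Since $R_N=\Rt+g\pp\qq^*$, the scalar factor is within $\Op(n^{-1/2})$ of a bounded $\FF_{N-1}$-measurable variable. The conditional mean of $\Psi^*\pp\qq^*\Psi$ is $f(N)/n+O(n^{-2})$. So these terms are $\simeq0$ once $N\ge N_0+\ell n/3$.

Let $F(y,y')=F_{\min(y,y')-1}(y,y')$, which is $O(1)$ and vanishes for $|y-y'|\ge2n$. Let $N'=N_0+\lfloor\ell n/2\rfloor$. For $y,y'>N'$, summation gives
\begin{equation}\label{eq:F}
F(y,y')=\sum_{x<\min(y,y')}\bigl(\K(y,x)F(x,y')+F(y,x)\K(y',x)\bigr)+\Op(n^{-1/2}).
\end{equation}
We treat each of the $k^2$ entries of $F$ as a matrix indexed by $(N',N_2]$. Let $F^+$ and $F^-$ be its strictly upper and strictly lower triangular parts, and let $L=I-\K$. Then \eqref{eq:F} reads $LF^++F^-L^\top=\mathcal E$. The entries of $\mathcal E$ are $\Op(n^{-1/2})$, except on the diagonal and for $y,y'\le N'+2n$, where they are $O(1)$. Hence
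\[
F^+(L^\top)^{-1}+L^{-1}F^-=L^{-1}\mathcal E(L^\top)^{-1}.
\]
The first term is strictly upper triangular and the second is strictly lower triangular. By Lemma~\ref{lem:renewal}(a), the off-diagonal entries of the right-hand side with $y,y'\ge N_1-2n$ are $\Op(n^{-1/2})$. Multiplying the two triangular parts by $L^\top$ and $L$, respectively, gives the same bound for $F^\pm$. Finally, \eqref{eq:F} gives $F(N,N)\prec n^{-1/2}$.
\end{proof}

\subsection{Products with complex conjugation}
Put
\[
Q(y)=n\Psi^*R_{y-1}^*S_yR_{y-1}\Psi,\qquad\widetilde Q(y)=n\Psi^*R_{y-1}S_yR_{y-1}^*\Psi .
\]
With $\varphi$ as in Lemma~\ref{lem:phi}, define the mean steps
\[
\mu(x)=\sum_y\kappa(y,x)(\varphi(y)-\varphi(x)),\qquad\tilde\mu(x)=\sum_y\tilde\kappa(y,x)(\varphi(y)-\varphi(x)).
\]
All four functions are $O(1)$ w.o.p.

\begin{proposition}\label{prop:Q}
For $N_1<x\le N_2$,
\[
Q(x)=\frac{n\tilde\mu(x)}{\sigma\im m}I+\Op(n^{-1/4}),\qquad\widetilde Q(x)=\frac{n\mu(x)}{\sigma\im m}I+\Op(n^{-1/4}).
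\]
Moreover, $\sum_{N_1<x\le N_2}\mu(x)\tilde\mu(x)=\ell\sigma+\Op(n)$.
\end{proposition}
\begin{proof}
By \eqref{eq:colsum}, the column sums of $\kappa$ and $\tilde\kappa$ are $1+\Op(1/n)$. Normalizing them to be exactly $1$ does not affect the estimates below, and we do so. We consider $N,y,y'\ge N':=N_0+8n$.

\emph{Step 1: renewal equation for $Q$.} Summing the first line of \eqref{eq:two} gives
\[
n\Psi^*R_N^*S_yR_N\Psi=\sum_{x\le N}\kappa(y,x)Q(x)+\Op(n^{-1/2}).
\]
We first take $y=N+1$. Then we sum over $y>N$ and use \eqref{eq:ward} and $Y_{N'}=I+\Op(n^{-1/2})$. This yields
\begin{equation}\label{eq:Qren}
Q=\kappa Q+\Op(n^{-1/2}),\qquad\sum_{x\le N'<y}\kappa(y,x)Q(x)=\frac n{\im m}I+\Op(n^{1/2}).
\end{equation}

\emph{Step 2: factorization.} At step $z$ we have $R_ze_z=g\pp$. The first line of \eqref{eq:two} with $v=v'=e_z$ thus gives, for $z\in J_N$ and $y>N$,
\[
e_z^*R_N^*S_yR_Ne_z=\kappa(y,z)+\sum_{z<x\le N}\kappa(y,x)\,e_z^*R_{x-1}^*S_xR_{x-1}e_z+\Op(n^{-3/2}).
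\]
Multiplying by $S_{zy'}$, where $y'>N$, and summing over $z$, we get
\[
\Tr S_yR_NS_{y'}R_N^*=\sum_{x\le N}\kappa(y,x)\tilde\kappa(y',x)+\Op(n^{-3/2}).
\]
For $N=\min(y,y')-1$ and $y\ne y'$, this says that
\begin{equation}\label{eq:WH}
S_{yy'}=\kappa(y,y')+\tilde\kappa(y',y)-\sum_x\kappa(y,x)\tilde\kappa(y',x)+\Op(n^{-3/2}).
\end{equation}
All terms vanish for $|y-y'|\ge2n$.

\emph{Step 3: renewal equation for $\tilde\mu$.} We claim that
\begin{equation}\label{eq:muren}
\tilde\mu=\kappa\tilde\mu+\Op(n^{-1/2}),\qquad\sum_{x\le N<y}\kappa(y,x)\tilde\mu(x)=\sigma+\Op(n^{1/2}).
\end{equation}
Multiply \eqref{eq:WH} by $\varphi(y')-\varphi(y)$ and sum over $y'$. The left-hand side vanishes, and the three terms on the right give
\[
\sum_x\kappa(y,x)(\varphi(x)-\varphi(y))+\tilde\mu(y)-\sum_x\kappa(y,x)\bigl(\tilde\mu(x)+\varphi(x)-\varphi(y)\bigr).
\]
This proves the first identity. For the second, normalize $\varphi(N)=0$, and put $\iota=\one_{(N,\infty)}$ and $b(x)=\sum_{y>N}\kappa(y,x)$. Multiply \eqref{eq:WH} by $(\iota(y')-\iota(y))\varphi(y')$ and sum over $y,y'$. By \eqref{eq:current}, the left-hand side gives $\sigma$. The right-hand side gives
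\[
\sum_x\Bigl[(\iota(x)-b(x))\varphi(x)+\sum_{y'}\tilde\kappa(y',x)(b(x)-\iota(x))\varphi(y')\Bigr]=\sum_{x\le N}b(x)\tilde\mu(x),
\]
because $b(x)=1$ for $x>N$.

\emph{Step 4: conclusion.} Let $d=Q-\frac{n\tilde\mu}{\sigma\im m}I$. By \eqref{eq:Qren} and \eqref{eq:muren}, on the interval $(N',N_2]$ we have $(I-\kappa)d=a+\Op(n^{-1/2})$, where $a(y)=\sum_{x\le N'}\kappa(y,x)d(x)$. The function $a$ is bounded, it is supported on $(N',N'+2n]$, and its sum is $\Op(n^{1/2})$. Lemma~\ref{lem:renewal}(b) gives $d\prec\ell n^{-1/2}$ on $(N_1,N_2]$. The proof for $\widetilde Q$ is the same, with $\kappa$ and $\tilde\kappa$ interchanged.

Finally, normalize $\varphi(N_1)=0$, so that $\varphi(N_2)=\ell$. Changing the order of summation,
\begin{align*}
\sum_{N_1<x\le N_2}\mu(x)\tilde\mu(x)={}&\sum_{N_1<y\le N_2}\varphi(y)(\kappa\tilde\mu-\tilde\mu)(y)\\
&+\Bigl(\sum_{x\le N_2<y}-\sum_{x\le N_1<y}\Bigr)\kappa(y,x)\tilde\mu(x)\varphi(y).
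\end{align*}
By \eqref{eq:muren} and Lemma~\ref{lem:phi}, this equals $\Op(\ell^2n^{1/2})+\ell\sigma+O(n)$.
\end{proof}

\section{Lyapunov exponents and the limit law}\label{sec:main}
We return to $\Phi_j=\log\det Y_{jn}$ and put $\lambda_k=k(k+2-\beta)/\xi$.

\begin{proposition}\label{prop:step}
For every $j\ge3n^2$ there is a real $\FF_{(j+\ell)n}$-measurable variable $\MM_j$, with $\E_{jn}\MM_j=0$ and $\E_{jn}\MM_j^4\le C(\ell/n)^2$, such that
\[
\Phi_{j+\ell}-\Phi_j=\MM_j-\ell\lambda_k+\Op(\ell n^{-5/4}),\qquad\E_{jn}\MM_j^2=\frac{4k\ell}{\beta\xi}+\Op(\ell n^{-5/4}),
\]
and $\max_{0\le r\le\ell}|\Phi_{j+r}-\Phi_j|\prec n^{-1/4}$. These estimates hold uniformly in $j$, and conditionally on $\FF_{(j-3n^2)n}$.
\end{proposition}
\begin{proof}
Condition on all entries in the rows of the first $j-3n^2$ blocks, and eliminate these blocks. This produces a new boundary condition $\Sigma$ and a new matrix $\Psi$ of rank $k$, and it does not change the relevant $Y_N$. We may therefore assume that $jn=N_1$. By Lemma~\ref{lem:iso}, the estimates of Section~\ref{sec:prod} remain valid after renormalizing $\Psi$ so that $Y_{N_1}=I$.

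Let $N_1<N\le N_2$. We work on the event in $\FF_{N-1}$ on which $\NN_{N-1}$ occurs and the estimates for $R_{N-1}$ from Proposition~\ref{prop:stab} and Section~\ref{sec:prod} hold with a factor $n^\eps$, for the finitely many test vectors and matrices used below. On this event put $w_N=\Psi^*\delta_N\Psi$, and put $w_N=0$ otherwise. With $\va=\Psi^*\Rt h$ and $\vb=\Psi^*\Rt^*h$, \eqref{eq:incr}, \eqref{eq:g} and Proposition~\ref{prop:flat} give
\begin{equation}\label{eq:w}
\begin{gathered}
w_N=g\,\va\vb^*-m\E_{N-1}\va\vb^*+\Op(n^{-5/2}),\qquad\E_{N-1}\va\vb^*\prec n^{-3/2},\\
g=m+m^2(\chi+\vartheta')+m^3\chi^2+\Op(n^{-3/2}).
\end{gathered}
\end{equation}
Here $\vartheta'\prec1/n$ is $\FF_{N-1}$-measurable. Since $|g|\le C$, the errors are also controlled in every conditional $L^p$ norm.

\emph{Step 1: the drift.} We show that $\E_{N-1}w_N\prec n^{-5/2}$. By \eqref{eq:w}, it is enough to prove this bound for $\E_{N-1}\chi\va\vb^*$ and $\E_{N-1}\chi^2\va\vb^*$. In this step $\E$ stands for $\E_{N-1}$.

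Write $h_x=S_{xN}^{1/2}\zeta_x$. An entry of $\va\vb^*$ has the form $\sum_{x,y}\alpha_x\alpha'_y\zeta_x\bar\zeta_y$, where $\alpha_x=(\psi^*\Rt)_xS_{xN}^{1/2}$, $\alpha'_y=S_{yN}^{1/2}(\Rt\psi')_y$, and $\psi,\psi'$ are columns of $\Psi$. By Lemma~\ref{lem:iso}, $\alpha_x,\alpha'_y\prec1/n$. Also
\[
\chi=\frac1n\sum_{x,y}\Omega_{xy}(\bar\zeta_x\zeta_y-\one_{x=y})-H_{NN},\qquad\Omega=nS_N^{1/2}\Rt S_N^{1/2},\qquad\|\Omega\|\le C .
\]
The matrix $\Omega$ is symmetric if $\beta=1$, and $\E\zeta_x^2=0$ if $\beta=2$. Therefore
\[
\sum_{x,y}\alpha_x\alpha'_y\E[\chi\zeta_x\bar\zeta_y]=\frac{3-\beta}n\sum_{x,y}\alpha_x\Omega_{xy}\alpha'_y+\frac1n\sum_x(\E|\zeta_x|^4-4+\beta)\Omega_{xx}\alpha_x\alpha'_x .
\]
The first term is a multiple of $\psi^*\Rt S_N\Rt S_N\Rt\psi'$. In the second, $\Omega_{xx}=mnS_{xN}+\Op(n^{-1/2})$ by Lemma~\ref{lem:iso}. Both terms are thus $\Op(n^{-5/2})$ by Proposition~\ref{prop:flat}.

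We turn to $\sum_{x,y}\alpha_x\alpha'_y\E[\chi^2\zeta_x\bar\zeta_y]$. The part of $\chi$ which involves $\zeta_x$ has $L^p$ norm $O(1/n)$. Hence $\E[\chi^2|\zeta_x|^2]=\E\chi^2+O(n^{-3/2})$, and the terms with $x=y$ contribute
\[
\E\chi^2\sum_x\alpha_x\alpha'_x+\Op(n^{-5/2})\prec n^{-5/2}.
\]
For $x\ne y$ write $\chi=\chi_0+\chi_x+\chi_y+\chi_{xy}$, according to which of $\zeta_x,\zeta_y$ a summand involves. Since $\chi_0$ is centered, only $2\chi_x\chi_y$ and $\chi_{xy}(2\chi_x+2\chi_y+\chi_{xy})$ contribute. We compute the first contribution and bound the second by H\"older's inequality. With $t_x=\E|\zeta_x|^2\zeta_x$, this gives
\[
n^2\E[\chi^2\zeta_x\bar\zeta_y]=2\Omega_{xx}\Omega_{yy}t_x\bar t_y+2(3-\beta)^2(\Omega^2)_{xy}+O(|\Omega_{xy}|+|\Omega_{yx}|).
\]
The absolute values of the entries of $\Omega$ and $\Omega^2$ sum to $O(n^{3/2})$, so the last two terms contribute $\Op(n^{-5/2})$. By Lemma~\ref{lem:iso}, $\sum_x\alpha_x\Omega_{xx}t_x$ and $\sum_y\alpha'_y\Omega_{yy}\bar t_y$ are $\Op(n^{-1/2})$. The first term therefore contributes $\Op(n^{-3})$.

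\emph{Step 2: the variance.} By \eqref{eq:w}, $w_N=m\va\vb^*+\Op(n^{-3/2})$. The conditional covariance matrices of $\va$ and $\vb$ are $\widetilde Q(N)/n$ and $Q(N)/n$, up to $O(n^{-2})$. If $\beta=2$, their second moments without conjugation vanish. If $\beta=1$, then $\vb=\bar\va$. Since $\alpha_x,\alpha'_x\prec1/n$, fourth moments obey Wick's formula up to $\Op(n^{-3})$. Put $r_N=\mu(N)\tilde\mu(N)/(\sigma\im m)^2$. Proposition~\ref{prop:Q} gives, up to $\Op(n^{-9/4})$,
\[
\E_{N-1}\|\va\|^2\|\vb\|^2=k(k+2-\beta)r_N,\qquad\E_{N-1}|\vb^*\va|^2=\frac{2k}\beta r_N,\qquad\E_{N-1}(\vb^*\va)^2=0 .
\]
With the same error,
\[
\E_{N-1}\Tr(\im w_N)^2=\frac{k(k+2-\beta)}2r_N,\qquad\E_{N-1}(\Tr\im w_N)^2=\frac k\beta r_N .
\]
Moreover, $\sum_Nr_N=4\ell/\xi+\Op(1/n)$ by Proposition~\ref{prop:Q}.

\emph{Step 3: summation.} Let $Z=\sum_N\im w_N$, so that $Y_{N_2}=I+Z$ w.o.p. By Step 1, $Z$ is a sum of $\ell n$ martingale differences of size $1/n$, up to a drift $\Op(\ell n^{-3/2})$. Its conditional $L^p$ norms are thus $O((\ell/n)^{1/2})$. By Step 2,
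\[
\E_{N_1}\Tr Z^2=2\ell\lambda_k+\Op(\ell n^{-5/4}),\qquad\E_{N_1}(\Tr Z)^2=\frac{4k\ell}{\beta\xi}+\Op(\ell n^{-5/4}).
\]
Now $\log\det(I+Z)=\Tr Z-\frac12\Tr Z^2+\Op((\ell/n)^{3/2})$. We obtain $\MM_j$ by subtracting from $\Tr Z-\frac12\Tr Z^2$ its conditional mean. The bound on the maximum follows from Lemma~\ref{lem:iso}.
\end{proof}

It remains to control the exceptional events over an infinite time horizon. Fix $\eps\in(0,1/4)$ and $j_0\ge3n^2$, and let $j_i=j_0+i\ell$. Let $\rho_i\ge0$ be the smallest number such that
\[
|\Phi_{j_{i+1}}-\Phi_{j_i}-\MM_{j_i}+\ell\lambda_k|\le\ell n^{-5/4+\eps}+\rho_i,\qquad\max_{0\le r\le\ell}|\Phi_{j_i+r}-\Phi_{j_i}|\le n^{-1/5}+\rho_i .
\]
Then, for every $r\ge0$,
\begin{equation}\label{eq:decomp}
\Bigl|\Phi_{j_0+r}-\Phi_{j_0}+r\lambda_k-\sum_{i<\lfloor r/\ell\rfloor}\MM_{j_i}\Bigr|\le rn^{-5/4+\eps}+2n^{-1/5}+\sum_{i\le r/\ell}\rho_i .
\end{equation}
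Conditionally on $\FF_{(j_i-3n^2)n}$, the variable $\rho_i$ vanishes w.o.p. Its conditional fourth moment is at most $n^C$, by Lemma~\ref{lem:lyap} and \eqref{eq:logT}. Its conditional second moment is therefore at most $n^{-20}$. After conditional centering, the $\rho_i$ are martingale differences along each residue class modulo $4n^2$. The martingale law of large numbers and the H\'ajek--R\'enyi inequality, applied to each class, give
\begin{equation}\label{eq:rho}
\limsup_{p\to\infty}\frac1p\sum_{i<p}\rho_i\le n^{-10}\quad\text{a.s.},\qquad\P\Bigl(\sup_{p\ge1}\frac1p\sum_{i<p}\rho_i>n^{-2}\Bigr)\le\frac1n .
\end{equation}

\begin{theorem}\label{thm:main}
Fix $C_0$, $E\in(-2,2)$, $k\ge1$ and $\eps>0$. For all sufficiently large $n$, every band matrix of width $n$ satisfies
\[
\Bigl|\gamma_k-\frac{k-1+1/\beta}{(4-E^2)\,\sigma}\Bigr|\le n^{-5/4+\eps}.
\]
Moreover, $j^{-1}\log s_k(G_j)\to-\gamma_k$ almost surely as $j\to\infty$.
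\end{theorem}
\begin{proof}
By \eqref{eq:decomp}, \eqref{eq:rho} and the martingale law of large numbers, all limit points of $\Phi_j(\Psi)/j$ are a.s.\ within $2n^{-5/4+\eps}$ of $-\lambda_k$. Since $\lambda_1\ge c/n$, the case $k=1$ verifies the hypothesis of Lemma~\ref{lem:lyap}. That lemma gives the statement about $G_j$, and
\[
|2(\gamma_1+\dots+\gamma_k)-\lambda_k|\le2n^{-5/4+\eps}.
\]
It remains to note that $(\lambda_k-\lambda_{k-1})/2=(k-1+1/\beta)/\xi$ and that $\eps$ is arbitrary.
\end{proof}

Since $\sigma$ is of order $n$, this proves \eqref{eq:main}. We finish with the perpetuity itself.

\begin{theorem}\label{thm:perp}
Fix $C_0$ and $E\in(-2,2)$. For all sufficiently large $n$, the series
\[
P_j=\sum_{i\ge j}M_{j+1}^*\cdots M_i^*\,B_i\,M_i\cdots M_{j+1}
\]
converges almost surely and solves \eqref{eq:perp}. Let $\psi\in\F^n\setminus\{0\}$ and $j_0\ge3n^2$ be deterministic, and put $\psi_j=M_j\cdots M_2\psi$ and $y_j=\psi_j^*B_j\psi_j$. Then, as $n\to\infty$,
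\[
\Bigl(\frac{y_{j_0+\lfloor t\xi\rfloor}}{y_{j_0}}\Bigr)_{t\ge0}\xrightarrow{\ d\ }\Bigl(\exp\Bigl(\frac{2\mathsf B_t}{\sqrt\beta}-\frac{2t}\beta\Bigr)\Bigr)_{t\ge0},\qquad\frac{\psi_{j_0}^*P_{j_0}\psi_{j_0}}{\xi\,y_{j_0}}\xrightarrow{\ d\ }\frac\beta{2\mathbf e},
\]
where $\mathsf B$ is a standard Brownian motion and $\mathbf e$ is a standard exponential variable.
\end{theorem}
\begin{proof}
By the preceding proof, $y_j$ decays exponentially a.s.\ for each $\psi$. The series therefore converges, and $\psi_{j_0}^*P_{j_0}\psi_{j_0}=\sum_{r\ge0}y_{j_0+r}$.

Take $k=1$, so that $\Phi_j=\log y_j$ and $\lambda_1=2/(\beta\xi)$. By Proposition~\ref{prop:step}, the conditional variances of $\MM_{j_i}$, $i<t\xi/\ell$, sum to $4t/\beta+o(1)$ in probability, and their fourth moments sum to $o(1)$. The first convergence follows from the martingale functional central limit theorem \cite{HH}, \eqref{eq:decomp} and \eqref{eq:rho}.

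Next apply the H\'ajek--R\'enyi inequality to the martingale in \eqref{eq:decomp}. For $T\ge1$ it shows that, with probability at least $1-C/T-o(1)$,
\[
y_{j_0+r}\le y_{j_0}e^{-r/(\beta\xi)}\qquad\text{for all }r\ge T\xi .
\]
The terms with $r\ge T\xi$ are thus negligible as $T\to\infty$, and the normalized sum converges in law to
\[
\int_0^\infty e^{2\mathsf B_t/\sqrt\beta-2t/\beta}\,{\rm d}t\stackrel d=\beta\int_0^\infty e^{2(\mathsf B_s-s)}\,{\rm d}s .
\]
By Dufresne's identity \cite{Duf}, the last integral has the law of $1/(2\mathbf e)$.
\end{proof}

\appendix
\section{Proof of the renewal lemma}\label{app}
Fix $y$ and put $t(x)=U(y,x)$, so that $t(x)=0$ for $x\ge y$ and
\[
t(x)=\K(y,x)+\sum_{z>x}t(z)\K(z,x).
\]
Gronwall's inequality gives $|t|\le C/n$ on $[y-6n,y]$. For $x<y-2n$ the first term is absent. Suppose, then, that $t=t\K$ at all sites up to $N$. We compare $t$ on the windows $(N,N+2n]$ and $(N-3n,N-n]$. Iterating the comparison proves the lemma.

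(a) Assume that $|t|\le1$ on $(N,N+2n]$. For $x\le N$,
\[
(|t(x)|-1)_+\le n^{-1/5}+\frac Cn\sum_{x<z\le N}(|t(z)|-1)_+ ,
\]
so $|t|\le1+Cn^{-1/5}$ on $(N-3n,N]$. Let $x\in(N-3n,N-n]$. Split each entry of $\K$ into $m^2S$ and a remainder. In the terms $m^2S_{xz'}t(z')$ with $x<z'\le x+n/2$, substitute the equation for $t(z')$. This expresses $t(x)$ as a combination of values of $t$ with total absolute weight at most $(1+n^{-1/5})^2$.

For each $z\in(x+n/2,x+n]$, the coefficient of $t(z)$ contains the two summands
\[
m^2S_{xz}\qquad\text{and}\qquad m^4\sum_{x<z'\le x+n/2}S_{xz'}S_{z'z},
\]
both of modulus at least $c/n$. Since $|1+m^2|=|E|<2$, combining them lowers the total weight by at least $c/n$. Summing over $z$ gives $|t(x)|\le1-c$.

(b) Here $t(x)$ is a convex combination of later values. After an affine change, $0\le t\le1$ on $(N,N+2n]$, and then also at all earlier sites. Replacing $t$ by $1-t$ if necessary, its mean over $(N-n/4,N]$ is at least $1/2$. Since $\K(z,x)\ge c/n$ for $0<z-x\le n$, we get $t\ge c$ on the preceding interval of length $n/4$. Repeating this a bounded number of times gives $t\ge c$ on $(N-3n,N-n]$. The oscillation of $t$ is thus reduced by a factor $1-c$. The claim follows with $u(y)=U(y,\min\Lambda)$. \qed

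\end{document}
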